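\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\bu}{\bar u}
\newcommand{\bv}{\bar v}
\newcommand{\su}{\mathsf u}
\newcommand{\tm}{\tilde m}
\newcommand{\jj}{\mathbf j}
\newcommand{\kk}{\langle k\rangle}
\newcommand{\xx}{\langle x\rangle}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}}
\allowdisplaybreaks

\title{Global-in-$x$ Validity of the Steady Prandtl Approximation\\ for 2D Navier-Stokes Flows with Unprepared Inflow Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

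\begin{document}
\maketitle

\begin{abstract}
We solve the Dirichlet problem for the 2D stationary Navier-Stokes equations with small viscosity $\eps$ on the quadrant. The inflow profile is prescribed exactly. It need not be close to Blasius or monotone, it need not satisfy any Prandtl compatibility condition, and it may contain a general outer shear flow. The solution never separates, and it follows the Prandtl solution $\bu$ with the same datum for all $x>0$:
\[
|u^\eps-\bu|+|v^\eps|\lesssim \kappa^{1-\delta}\,\bu,\qquad \kappa=\eps^{\frac14}\Big((x+\eps^{\frac38})^{-\frac13}+(1+x)^{-\frac14}\Big).
\]
Both the uniform relative error $\eps^{1/8}$ and the decay rate $x^{-1/4}$ have optimal exponents. As a consequence, the classical Euler-Prandtl ansatz for a nonconstant outer shear flow is valid for $x\ll\eps^{-1}$, and fails at leading order for $x\gg\eps^{-1}$.
\end{abstract}

\section{Introduction}

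Prandtl's boundary layer theory, \cite{Prandtl}, makes a concrete prediction about a steady, slightly viscous flow along a plate. One measures the velocity on a cross-section and solves a parabolic equation with this datum. The result should describe the flow everywhere downstream.

Iyer and Masmoudi, \cite{IM}, gave the first justification of the theory along an entire semi-infinite plate at rest. Their flows are close to the Blasius solution and have a uniform outer stream. They are also \textit{prepared}: the inflow velocity cannot be given in advance, because it is the trace of a long asymptotic expansion. The purpose of this work is to prove the prediction for the boundary value problem itself, without these three restrictions, and to identify the errors that unprepared data create.

\subsection{The Setting}

On $\mathcal Q:=(0,\infty)\times(0,\infty)$, with coordinates $(x,Y)$, we consider
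\begin{equation}\label{NS}
\mathbf u^\eps\cdot\nabla_{x,Y}\mathbf u^\eps+\nabla_{x,Y}P^\eps=\eps\Delta_{x,Y}\mathbf u^\eps,\qquad u^\eps_x+v^\eps_Y=0,\qquad \mathbf u^\eps=[u^\eps,v^\eps].
\end{equation}
With $y:=Y/\sqrt\eps$, the boundary conditions are
\begin{equation}\label{BC}
\mathbf u^\eps|_{Y=0}=0,\qquad \mathbf u^\eps|_{x=0}=[U_0(y),\sqrt\eps\,V_0(y)],\qquad [u^\eps-U_0,v^\eps]\xrightarrow{Y\to\infty}0 .
\end{equation}
We compare the solution with that of the Prandtl system
\begin{equation}\label{Pr}
\bu\bu_x+\bv\bu_y=\bu_{yy},\qquad \bu_x+\bv_y=0,\qquad [\bu,\bv]|_{y=0}=0,\qquad \bu|_{x=0}=U_0 .
\end{equation}

\subsection{Asymptotics as $\eps\to0$ (The Datum)}

Fix constants $M_k\ge1$, $k\ge0$. Our only assumptions on the datum are, for $k\ge 0$,
\begin{align}
\label{H1}&U_0(0)=0,\quad U_0\ge M_0^{-1}\min(y,1), && |U_0^{(k)}|\le M_k(1+y)^{-k},\\
\label{H2}&V_0(0)=V_0'(0)=0, && |V_0^{(k)}|\le M_k(1+y)^{-k}(1+\sqrt\eps y)^{-\frac12}.
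\end{align}
The conditions at $y=0$ are necessary for the velocity to be $C^1$ at the corner. Parallel inflow, $V_0=0$, is allowed. The datum may depend on $\eps$, and $U_0$ need not have a limit at infinity. In particular, \eqref{H1} holds uniformly in $\eps$ for
\begin{equation}\label{shear}
U_0(y)=U_P(y)\,u_E(\sqrt\eps y),
\end{equation}
where $U_P$ is a fixed profile satisfying \eqref{H1} with $U_P(\infty)=1$, and $u_E$ is a shear flow with $u_E(0)=1$, $\inf u_E>0$ and $|u_E^{(k)}(Y)|\lesssim(1+Y)^{-k}$.

For comparison, \cite{IM} takes $u_E=1$, and $U_P$ in a small neighborhood of Blasius with compatibility conditions of high order. There the inflow velocity agrees, up to $O(\eps^{100})$, with an expansion containing $400$ orders of correctors. Half of the components of these correctors cannot be prescribed at $x=0$.

\subsection{Main Theorem}

Write $\xx=1+x$ and
\begin{equation}\label{kappa}
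\kappa(x):=\eps^{\frac14}\Big((x+\eps^{\frac38})^{-\frac13}+\xx^{-\frac14}\Big)\lesssim\eps^{\frac18}.
\end{equation}

\begin{theorem}\label{thm:main}
Fix $(M_k)$ and $0<\delta\le\frac18$. There are $\eps_0,C>0$ such that, for $0<\eps\le\eps_0$ and every datum satisfying \eqref{H1} - \eqref{H2}, the problem \eqref{NS} - \eqref{BC} has a solution $\mathbf u^\eps\in C^\infty(\mathcal Q)\cap C^1(\overline{\mathcal Q})$ with
\begin{equation}\label{main}
|u^\eps-\bu|+|v^\eps|\le C\kappa^{1-\delta}\,\bu,\qquad |v^\eps|\le C\kappa^{1-\delta}\Big(\frac{\eps}{\xx}\Big)^{\frac14}\qquad\text{on }\mathcal Q .
\end{equation}
It is the only solution of the form \eqref{ansatz} with $\|q\|_{\mathcal X}\le\eps^{1/5}$, where $\mathcal X$ is defined in \eqref{Xnorm}.
\end{theorem}

The first estimate is relative to $\bu$, which vanishes at the plate. Hence the wall shear equals its Prandtl value times $1+O(\kappa^{1-\delta})$, and the flow does not separate. For $x\ge1$ we have
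\[
\|u^\eps-\bu\|_{L^\infty_y}\lesssim(\eps/x)^{\frac14-\delta},\qquad \|v^\eps\|_{L^\infty_y}\lesssim(\eps/x)^{\frac12-\delta}.
\]
The next theorem shows that the exponents cannot be improved at either end of the plate. Recall the Blasius solution $f'(y/\sqrt{1+x})$, where $f'''+\frac12ff''=0$, $f(0)=f'(0)=0$ and $f'(\infty)=1$.

\begin{theorem}[Optimality]\label{thm:sharp}
Let $V_0=0$, let $U_0$ be independent of $\eps$, and let $\mathbf u^\eps$ be the solution in Theorem \ref{thm:main}.
\begin{itemize}
\item[(1)] If $U_0''(0)\ne0$, then for small $\eps$,
\[
\sup_{\mathcal Q}\frac{|u^\eps-\bu|}{\bu}\gtrsim\eps^{\frac18+\delta},\qquad \sup_{\mathcal Q}|u^\eps-\bu|\gtrsim\eps^{\frac14+\delta}.
\]
\item[(2)] If $U_0=f'$, then $\limsup_{x\to\infty}x^{\frac14+\delta}\|u^\eps-\bu\|_{L^\infty_y}=\infty$ for each $\eps\le\eps_0$.
\end{itemize}
\end{theorem}

In particular, the classical error $O(\sqrt\eps)$ fails for generic inflow profiles.

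\begin{corollary}[Asymptotics as $x\to\infty$]\label{cor}
Let $\mathbf u^\eps$ be the solution in Theorem \ref{thm:main}.
\begin{itemize}
\item[(1)] If $U_0(y)\to U_\infty$ as $y\to\infty$, then $\|u^\eps-U_\infty f'(y\sqrt{U_\infty/x})\|_{L^\infty_y}\to0$ as $x\to\infty$.
\item[(2)] Let $U_0$ be given by \eqref{shear}, let $u_P$ solve \eqref{Pr} with datum $U_P$, and set $u_{cl}:=u_E(Y)+u_P(x,y)-1$. Then $\|u^\eps-u_{cl}\|_{L^\infty_y}\to0$ as $\eps\xx\to0$. If $u_E$ is not constant, there are $c,C>0$, independent of $\eps$, such that $\|u^\eps-u_{cl}\|_{L^\infty_y}\ge c$ for all $x\ge C/\eps$.
\end{itemize}
\end{corollary}

A remark in \cite{IM} suggests that the global expansion extends to outer shear flows. By (2), an approximation that is uniform in $x$ must let the shear flow itself diffuse. This is why the whole profile $U_0$ enters \eqref{Pr}.

\begin{remark}[Limitations]
As in \cite{IM}, uniqueness is proved only in a ball. We do not treat non-shear outer flows, or a datum with $U_0(0)\ne0$. We do not remove the loss $\delta$, and we do not claim that the power $\eps^{1/4}$ is optimal at a fixed $x>0$. For prepared data, \cite{IM} obtains the smaller error $\sqrt\eps\xx^{-1/4+\delta}$, together with higher order terms.
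\end{remark}

\subsection{Existing Literature}

For \eqref{Pr}, global existence is due to Oleinik, \cite{OS}, and convergence to Blasius to Serrin, \cite{Serrin}. Rates of convergence are found in \cite{Iyer,WZ2,JLY,GZhao}, and smoothness up to the wall in \cite{WZ1}. The singularity created by $U_0''(0)\ne0$ was computed formally by Goldstein, \cite{Goldstein}.

At the Navier-Stokes level, expansions over a moving plate were justified by Guo and Nguyen, \cite{GN}, and globally by Iyer, \cite{IyerM}. For a short plate at rest, the first results are those of Guo and Iyer, \cite{GI}, and, for forced shear layers with a short period, of G\'erard-Varet and Maekawa, \cite{GVM}. The latter was extended in \cite{CWZ}. Gao and Zhang, \cite{GZ}, treat non-shear Euler flows on short plates, and concave layers on plates of any finite length. Recent works address axisymmetric flows in a short pipe, \cite{GLMZ}, and the half-plane with strong suction, \cite{MW}. The closest work to ours is \cite{IM}, with its companion \cite{IM2}. To our knowledge, the earlier results for an unforced inflow problem over an impermeable plate at rest all use boundary data adapted to an expansion.

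The length $\eps^{3/8}$ in \eqref{kappa} is the triple-deck scale of Stewartson and Messiter, \cite{Stew,Mess}. The mechanism behind Theorem \ref{thm:sharp}(2) is that vorticity is shed from an inlet on which the velocity is prescribed. It appears in the formal theory of channel entry flow, \cite{VD,Wilson}.

\subsection{Main Ingredients}

We divide the perturbation of the stream function by the background velocity, as in \cite{GI,GVM,GZ,IM}. Our first energy estimate follows the weighted estimates of \cite{GZ,IM}, including the use in \cite{IM} of a Hardy inequality with a precise constant. The remaining ingredients are as follows.
\begin{itemize}
\item[(1)] \underline{A scale-invariant linear estimate.} We construct no correctors, so the residual is of size $\eps^{1/4}$ and we cannot afford large losses. Proposition \ref{prop:local} recovers an $x$-derivative with no loss, on every length scale down to $\eps^{3/4}$. It rests on an energy estimate for the Orr-Sommerfeld equation, in the spirit of \cite{GVM,CWZ}.

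\item[(2)] \underline{Removal of concavity.} For a general profile, the energy estimate has a lower order term of unknown sign. We remove it by a compactness argument across dyadic scales. The limiting problem is a linearized porous medium equation, to which Oleinik's classical uniqueness argument applies (see \cite[Chapter 5]{Vaz}).

\item[(3)] \underline{Straightening of the outer streamlines.} Outside the layer, the perturbation of the scaled vertical velocity is of order one. The associated transport term is therefore not small. A change of variables of von Mises type, made only away from the wall, eliminates it.
\end{itemize}

\subsection{Notational Conventions}

From now on we work in $(x,y)$, and set $\nabla:=(\sqrt\eps\p_x,\p_y)$, $\dv:=\nabla\cdot$, $\Delta:=\eps\p_x^2+\p_y^2$ and $\jj:=(0,1)$. The norm $\|\cdot\|$ is that of $L^2$. We fix $\sigma:=\delta/16\le\frac1{128}$. Implicit constants depend only on $\delta$ and the $M_k$. The cut-off $\chi$ equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. We use the scales
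\[
x_*=\eps^{\frac38},\qquad \ell=x+x_*,\qquad D=\sqrt{1+x},\qquad d_0=x^{\frac13}+x^{\frac12},\qquad d=\ell^{\frac13}+\ell^{\frac12},
\]
and the weights $m=\frac y{y+D}$, $m_t=\frac{y+t}{y+D}$. Here $D$ is the thickness of the layer, and $d$ that of its viscous sublayer. Note that
\begin{equation}\label{scales}
d^3\approx\ell D,\quad \ell\le d^2\lesssim D^2,\quad \frac{\sqrt\eps D}{\ell}\lesssim\eps^{\frac18},\quad \frac{\sqrt\eps d}{\ell}\lesssim\eps^{\frac14},\quad \kappa\approx\frac{\eps^{1/4}D^{1/2}}{d}.
\end{equation}
Besides the Harnack and Schauder estimates for uniformly parabolic equations, we use three classical results.
\begin{itemize}
\item[(C1)] The equation $\su_x=\frac12(\su^2)_{\eta\eta}$ on $\eta>0$, with $\su|_{\eta=0}=0$ and a bounded, continuous, nonnegative datum, has a unique bounded nonnegative weak solution. It is continuous, smooth where positive, and obeys the comparison principle, \cite{Vaz}.
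\item[(C2)] Let $\eps=1$. Suppose $\psi\in H^2$ solves $\Delta^2\psi=\dv F$ in the intersection of $\mathcal Q$ with a ball, and $\psi=\nabla\psi=0$ on $\p\mathcal Q$. Then $\|\psi\|_{W^{3,p}}$ on a smaller ball is bounded by $C(\|F\|_{L^p}+\|\psi\|)$, for $p=2$ and for $p>2$ close to $2$, \cite[Chapter 7]{Gris}. On the half-plane $\|\nabla^3\psi\|\lesssim\|F\|$, and this holds for each Fourier mode in $x$.
\item[(C3)] Let $\mathcal D$ be a subspace of a Hilbert space $H$. Let $\mathfrak b$ be bilinear on $H\times\mathcal D$, continuous in its first argument, with $\mathfrak b(q,q)\gtrsim\|q\|_H^2$ on $\mathcal D$. Then every bounded functional on $\mathcal D$ equals $\mathfrak b(q,\cdot)$ for some $q\in H$ (J.-L. Lions, see \cite[Section III.2]{Show}).
\end{itemize}

\subsection{Plan of the paper}

Section \ref{sec:2} constructs the background flow and the linearized operator. Section \ref{sec:3} introduces the space $\mathcal X$. Section \ref{sec:4} contains the linear theory. Theorem \ref{thm:main} is proved in Section \ref{sec:5}. Theorem \ref{thm:sharp} and Corollary \ref{cor} are proved in Section \ref{sec:6}.

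\section{The Remainder System}\label{sec:2}

Write $[u^\eps,v^\eps]=[\Psi_y,-\sqrt\eps\Psi_x]$. Then \eqref{NS} is equivalent to
\begin{equation}\label{stream}
\dv\big(B(\Psi,\Psi)-\nabla\Delta\Psi\big)=0,\qquad B(f,g):=f_y\nabla g_x-f_x\nabla g_y .
\end{equation}
We set $\Psi_0:=\int_0^yU_0$ and $\bar\Psi:=\int_0^y\bu$.

\subsection{The Prandtl Solution}

In the von Mises variable $\eta=\bar\Psi$, the function $\su(x,\eta)=\bu(x,y)$ solves the equation in (C1), and $W:=\su^2$ solves $W_x=\sqrt W\,W_{\eta\eta}$. We define $\bu$ through (C1) and $y=\int_0^\eta\su^{-1}$. For compatible data this is Oleinik's solution. We need bounds that are uniform in the class \eqref{H1}, down to $x=0$. We start with a local lemma, whose first step is Krylov's boundary argument, \cite{Krylov}.

\begin{lemma}\label{lem:wall}
Let $W\approx\eta$ solve $W_x=\sqrt W\,W_{\eta\eta}$ on $(\frac12,2)\times(0,2)$. Suppose $|W-c\eta|\le\Lambda\eta$ for constants $c$ and $\Lambda\lesssim1$. Then, for $x$ near $1$ and $\eta\le1$, every derivative of $W/\eta-c$ in the variables $(x,\sqrt\eta)$ is $O(\Lambda)$.
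\end{lemma}

\begin{proof}
The operator $P:=\p_x-\sqrt W\p_\eta^2$ annihilates $W$ and $\eta$. After rescaling, it is uniformly parabolic on boxes of size $\eta^{3/2}\times\eta$. We shrink the domain at each step without comment.

\step{Step 1: Oscillation.} Suppose $c_1\eta\le W\le c_2\eta$ on a box $(x_1-r^{3/2},x_1)\times(0,r)$, and rescale to $r=1$. Fix a small $\eta_0$. By Harnack's inequality, one of $W-c_1\eta$ and $c_2\eta-W$ is $\gtrsim c_2-c_1$ on $\{\eta=\eta_0,\ x\ge x_1-\frac12\}$. Let $\zeta(x)$ decrease from $2\eta_0$ at $x_1-\frac12$ to $0$ at $x_1-\frac14$, with $|\zeta'|\lesssim\eta_0$. Then $P(\eta+\eta^{3/2}-\zeta)\le0$. By comparison, the oscillation of $W/\eta$ drops by a fixed factor on a smaller box. It is therefore $O(\Lambda r^\alpha)$ for some $\alpha\in(0,1)$. Interior estimates now give $|W_x|\lesssim\Lambda\eta^{\alpha-1/2}$.

\step{Step 2: Derivatives in $x$.} A difference quotient $g$ of $W$ in $x$ solves $Pg=\mathcal Vg$ with $|\mathcal V|\lesssim\eta^{\alpha-3/2}$. It is $O(\eta)$, with a constant depending on the step. For small $\eta$,
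\[
(P-\mathcal V)\sqrt\eta\gtrsim\eta^{-1},\qquad (P-\mathcal V)(\eta-\eta^{1+\frac\alpha2})\gtrsim\eta^{\frac{\alpha-1}2}.
\]
The first inequality gives a maximum principle for functions that are $O(\eta)$. Apply it to $g$ times a cut-off in $x$, with the second function as a barrier. This yields $|W_x|\lesssim\Lambda\eta$.

Suppose $|\p_x^iW|\lesssim\Lambda\eta$ for $1\le i\le j$. Interior estimates give $|\p_x^{j+1}W|\lesssim\Lambda\eta^{-1/2}$. Differentiating $W_x/\sqrt W=W_{\eta\eta}$, we see that a difference quotient $g$ of $\p_x^jW$ satisfies $|g|+|Pg|\lesssim\sup_x|\p_x^{j+1}W|+\Lambda\eta$. The first barrier gives $|\p_x^{j+1}W|\lesssim\Lambda\sqrt\eta$. The second then gives $|\p_x^{j+1}W|\lesssim\Lambda\eta$.

\step{Step 3: Normal derivatives.} With $t=\sqrt\eta$, the bounded function $G=W/\eta$ solves $(t^3G_t)_t=8t^4(\sqrt G)_x$. Hence $G_t=8t^2\int_0^1r^4(\sqrt G)_x(x,rt)\,dr$, and we conclude by induction.
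\end{proof}

\begin{proposition}\label{prop:Pr}
We have $\bu\approx m$. For $x>0$ and $j,k\ge0$,
\begin{equation}\label{Prest}
|\p_x^j\p_y^k\bu|+d_0|\p_x^j\p_y^k\bv|\lesssim\frac{m_{d_0}}{x^j(y+d_0)^k},\qquad |\p_y^{k+2}\bu|\lesssim\frac1{(y+D)^2(y+d_0)^k}.
\end{equation}
\end{proposition}

\begin{proof}
The datum satisfies $\su_0\approx\min(\sqrt\eta,1)$ and $|(\eta\p_\eta)^k\su_0|\lesssim\su_0$. Let $\su_*$ be the Blasius solution in these variables. Comparison with $A\su_*(Ax,\eta)$, for $A$ large and for $A$ small, gives $\su\approx\min(\sqrt{\eta/D},1)$. Thus $\bu\approx m$.

Let $c=2U_0'(0)$, so that $|(\eta\p_\eta)^k(\su_0^2-c\eta)|\lesssim\eta^{3/2}$. For large $C_1$, the function $\eta(C_1x+\eta^{3/2})^{1/3}$ is a supersolution for $P$. Hence
\begin{equation}\label{couette}
|W-c\eta|\lesssim\eta\,(x^{\frac13}+\sqrt\eta).
\end{equation}
Set $Z:=W_x/(2W)=\bu_{yy}/\bu^2=-(\bv/\bu)_y$. We claim that $|Z|\lesssim(y+d_0)^{-2}$. We also claim that this bound, and the bound $\su\lesssim m_{d_0}$, persist under $x\p_x|_\eta$ and $(y+d_0)\p_y$.

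If $y\gtrsim d_0$, then $T:=\eta^2/\su\gtrsim x$. Apply Schauder estimates, up to the initial line, on a box of size $T\times\eta$. They give $|(T\p_x)^j(\eta\p_\eta)^kW|\lesssim W$. This suffices when $y\gtrsim D$, where $T\approx y^2$. In the remaining range $x,\eta\lesssim1$, apply them to $W-c\eta$. By \eqref{couette} we gain a factor $\sqrt\eta$, and $\sqrt\eta/T\approx y^{-2}$.

If $y\lesssim d_0$, rescale $x$ and $\eta$ by the current values of $x$ and $d_0^2/D$. Lemma \ref{lem:wall} applies with $\Lambda\approx d_0/D$, and $\Lambda/x\approx d_0^{-2}$. This proves the claims.

Finally, $\bv/\bu=-\int_0^\eta Z\su^{-1}$ is $O(1/d_0)$, and this bound persists in the same way. Since $\p_x|_y=\p_x|_\eta-(\bv/\bu)\p_y$ and $x/d_0\le d_0$, we may replace $\p_x|_\eta$ by $\p_x|_y$. This gives \eqref{Prest}.
\end{proof}

\subsection{Background Profiles}

We cut off the Prandtl solution near the inlet, and lift $V_0$. With $g:=\bar\Psi-\Psi_0$, set
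\begin{equation}\label{Psia}
\Psi^a:=\Psi_0+\Big(1-\chi\Big(\frac x{x_*}\Big)\Big)\chi\Big(\frac{\sqrt\eps y}x\Big)g-xV_0\,\chi\Big(\frac x{x_*+\sqrt\eps y}\Big),\qquad [a,b]:=[\Psi^a_y,-\Psi^a_x].
\end{equation}
This flow satisfies \eqref{BC}. We have $\Psi^a=\bar\Psi$ on $\mathcal P:=\{x\ge4x_*,\ \sqrt\eps y\le x/4\}$, and $b=V_0$ for $\sqrt\eps y\ge2x$. Define
\[
H^a:=B(\Psi^a,\Psi^a)-\nabla\Delta\Psi^a=\big(-\sqrt\eps(ab_x+bb_y-\Delta b),\ r-\Delta a\big),\qquad r:=aa_x+ba_y,
\]
as well as $\mathcal E^a:=\dv H^a$ and $\tm:=m+(\eps/D^2)^{1/4}$.

\begin{lemma}\label{lem:app}
For small $\eps$, we have $a\approx m$, $|a-\bu|\lesssim\kappa m$, and
\begin{equation}\label{ab}
|a_y|\lesssim\frac1{y+D},\qquad |\p_y^{k+2}a|\lesssim\frac1{(y+D)^2(y+d)^k},\qquad |\p_x^j\p_y^kb|\lesssim\frac{m_d}{d\,\ell^j(y+d)^k}.
\end{equation}
Moreover $\mathcal E^a=\dv F^a$, where
\begin{equation}\label{resid}
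\int_0^\infty\frac{|F^a|^2}{\tm^2}\,dy\lesssim\frac{\sqrt\eps}{d^2\ell},\qquad\text{and}\qquad y|\mathcal E^a|\lesssim\frac{\sqrt\eps}{d\ell}+\frac{\mathbf 1_{x\le4x_*}}d\quad\text{for }y\ge D .
\end{equation}
\end{lemma}

Since $b=b_y=0$ at the wall, \eqref{ab} implies
\begin{equation}\label{ab2}
|\p_x^jb|\lesssim\frac m{d\,\ell^j},\qquad |\p_x^{j+1}a|\lesssim\frac m{d(y+d)\ell^j}.
\end{equation}

\begin{proof}
\textit{Step 1: Profiles.} If $x\le1$ or $y\ge D$, then
\begin{equation}\label{gest}
|\p_x^j\p_y^kg|\lesssim x^{1-j}d_0^{-1}m_{d_0}(y+d_0)^{-k}.
\end{equation}
For $j\ge1$ this is \eqref{Prest}, because $g_x=-\bv$. For $j=0$ and $y\gtrsim d_0$, integrate in $x$. For $j=0$ and $y\le d_0$, use the second bound in \eqref{Prest} if $k\ge3$, and integrate from $y=d_0$ if $k\le2$.

Estimate \eqref{gest} covers the set where the cut-offs multiplying $g$ differ from $1$. On the support of the last term of \eqref{Psia} we have $\ell\lesssim x_*+\sqrt\eps y$, so that $|V_0^{(k)}|\lesssim d^{-1}(1+y)^{-k}$. Leibniz's rule now gives \eqref{ab}. It also gives $|a-\bu|\lesssim\eps^{1/8}m$ for $x\le4x_*$, and $|a-\bu|\lesssim\sqrt\eps\,m/d$ elsewhere.

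\step{Step 2: Residual.} By \eqref{scales}, \eqref{ab} and \eqref{ab2}, $|H^a_1|\lesssim\sqrt\eps\,m_d^2/(d\ell)$. Its contribution to \eqref{resid} from $\sqrt\eps y\le2\ell$ is at most
\[
\frac{C\eps}{d^2\ell^2}\Big(\frac\ell{\sqrt\eps}+\frac{d^4}{D^4}\,\frac{D^{3/2}}{\eps^{1/4}}\Big)\lesssim\frac{\sqrt\eps}{d^2\ell}.
\]
For $\sqrt\eps y\ge2\ell$ we have $b_x=0$, so $|H^a_1|\lesssim(dy)^{-1}$. For $\sqrt\eps y\gtrsim\ell$ we have $|H^a_2|\lesssim(dy)^{-1}$. On $\mathcal P$ we have $|H^a_2|=\eps|a_{xx}|\lesssim\sqrt\eps\,m/(d\ell)$. All of these contributions are admissible. The same computations, after one differentiation, give the bound on $\mathcal E^a$. For $x\le 4x_*$, that bound uses only \eqref{ab} and the fact that $b_x=0$ for $\sqrt\eps y\ge2\ell$.

It remains to treat $H_2^a$ for $x\le4x_*$ and $y\le\eps^{-1/8}$, where $d\approx\eps^{1/8}$. With $G=\Psi^a-\Psi_0$,
\[
r=(U_0G_{xy}-U_0'G_x)+(G_yG_{xy}-G_xG_{yy}).
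\]
The quadratic part is $O(1)$ by \eqref{gest} and \eqref{H2}. The same identity for $g$, together with \eqref{Pr}, shows that $U_0g_{xy}-U_0'g_x=O(1)$. Hence $U_0g_y-U_0'g=O(x)$, and the linear part is $O(1)$ too. Thus $|H^a_2|\lesssim1$ in this region. Also $|\p_yH^a_2|\lesssim1/d$ for $y\le d$.

We remove the wall value of $H^a_2$ with a pressure:
\[
\pi:=-\chi(\eps^{\frac18}y)\int_x^\infty H^a_2(x',0)\,dx',\qquad F^a:=H^a-(-\eps^{-\frac12}\pi_y,\ \pi_x).
\]
The subtracted field is divergence free and bounded. It is supported in $\{x\le4x_*,\ y\le2\eps^{-1/8}\}$, and its first component in $\{y\ge\eps^{-1/8}\}$. In the first set, $|F_2^a|\lesssim\min(y/d,1)$. The resulting contribution is $O(\eps^{-1/8})$, which is the size of $\sqrt\eps/(d^2\ell)$ there.
\end{proof}

\subsection{The good unknown}

For a perturbation $\psi=aq$, the linearization of \eqref{stream} at $\Psi^a$ is
\[
\mathcal Lq:=\dv(T-\nabla\Delta\psi),\qquad T:=a\nabla\psi_x+b\nabla\psi_y-\psi_x\nabla a-\psi_y\nabla b .
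\]
Expanding gives $T=a^2\nabla q_x+ab\nabla q_y+R$, where
\[
R_1=\sqrt\eps\big(rq_x+(a_xb-ab_x)q_y+(aa_{xx}-a_x^2+ba_{xy}-b_xa_y)q\big),\qquad R_2=2rq_y+(aa_{xy}+ba_{yy})q .
\]
We also write $\nabla^2\psi=a\nabla^2q+a_y(\jj\otimes\nabla q+\nabla q\otimes\jj)+R'$. By \eqref{scales}, \eqref{ab} and \eqref{ab2},
\begin{equation}\label{Rest}
d|r|\lesssim m\omega,\qquad d|R|+|R'|\lesssim m\,\omega\,Q_1,
\end{equation}
where $\omega:=(y+D)^{-1}+\eps^{1/8}D^{-1}$ and $Q_1:=|\nabla q|+|q|/y$.

\section{The Space $\mathcal X$}\label{sec:3}

\subsection{Definition of Norms}

Let $K$ be a large constant, fixed in Lemma \ref{lem:X0}. We take $\eps$ so small that $x_0:=K\eps^{3/4}\le x_*$. Set
\[
s:=x+x_0,\qquad h:=s^{\frac13}+s^{\frac12},\qquad w:=x_*^{\frac23}s^{-1}+s^{-\frac13}+s^{-2\sigma},\qquad Q_2:=|\nabla q|+\frac{\sqrt\eps|q|}s .
\]
Then $h^3\approx sD$, $h\le d$, $-w'\approx w/s$ and $sw\approx d^2D^{-4\sigma}$. Define
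\[
\|q\|_{X_0}^2:=\iint w\Big(m|\nabla^2q|^2+\frac{m^2}s|\nabla q|^2\Big),\qquad \|F\|_{\mathcal Y}^2:=\iint sw\,\frac{|F|^2}{\tm^2},
\]
and let $X_0$ be the completion of $C_c^\infty(\mathcal Q)$. By \eqref{resid},
\begin{equation}\label{Fa}
\|F^a\|_{\mathcal Y}^2\lesssim\sqrt\eps\int_0^\infty D^{-4\sigma}\frac{dx}\ell\lesssim\sqrt\eps\,|\log\eps| .
\end{equation}

For $j\ge0$, let $S_j=2^jx_0$ and $I_j=\{S_j\le s\le2S_j\}$. On this strip we use \textit{normalized variables}. With $L=\max(S_j,1)$, we divide $x$ by $L$, divide $y$, $q$ and all stream functions by $\sqrt L$, and multiply $F$ by $L$. The equations, and the bounds \eqref{ab}, keep their form, with $\eps$ replaced by $\nu:=\eps/L$ (also inside $\nabla$ and $Q_2$). The strip then has width $S:=\min(S_j,1)$, and
\begin{equation}\label{normal}
1\le D\le2,\quad m\approx\frac y{1+y},\quad \tm\approx m+\nu^{\frac14},\quad \nu^{\frac34}\le S\lesssim\ell\approx d^3,\quad \kappa\approx\frac{\nu^{1/4}}d\lesssim\nu^{\frac18}.
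\end{equation}
In these variables, with norms taken over the strip, define
\begin{align*}
n_j&:=S^{-\frac12}\|\sqrt m\nabla^2q\|+S^{-1}\|mQ_2\|+S^{-\frac23}\|Q_1+Q_2\|,\qquad\qquad f_j:=\|F/\tm\|,\\
[q]_j&:=n_j+\|\tm\nabla q_x\|+\|m\nabla^3q\|+\|\nabla^2q\|+\nu^{\frac1{16}}\|m^{\frac14}q_x\|_{L^2_xL^\infty_y(y\le4)}+\nu^{\frac14+\sigma}\|mq_x\|_\infty\\
&\qquad+\nu^\sigma\Big(\Big\|\frac m{\tm}Q_1\Big\|_\infty+\|m^{\frac34}\nabla^2q\|_{L^\infty_xL^2_y}+\|m^{-\frac14}Q_1\|_{L^\infty_xL^2_y}\Big).
\end{align*}
Let $\rho_j^2:=L^{-1/2}sw|_{s=S_j}$. In the original variables, $\rho_j^{-1}\approx\eps^{-1/4}\kappa D^{2\sigma}$ on $I_j$. The Banach space $\mathcal X$ consists of those $q\in X_0$ for which
\begin{equation}\label{Xnorm}
\|q\|_{\mathcal X}^2:=\sum_{j\ge0}\rho_j^2\,[q]_j^2<\infty .
\end{equation}

\subsection{Hardy-type Inequalities}

We use $\int\mu\,g^2t^{-2}dt\le4\int\mu\,(g')^2dt$, valid when $g(0)=0$ and $\mu$ is nonincreasing. Also, integrating $(y\chi(y/t))'g^2$ by parts gives
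\begin{equation}\label{Hardy}
\|g\|^2_{L^2(0,t)}\lesssim tD\|\sqrt m\,g_y\|^2_{L^2_y}+\|g\|^2_{L^2(t,2t)},\qquad 0<t\lesssim D .
\end{equation}

\begin{lemma}\label{lem:Hardy}
With a constant independent of $K$,
\begin{equation}\label{Hardy2}
\iint w\Big(\frac{Q_1^2}{hD}+\frac{m_h^2}sQ_2^2\Big)\lesssim\|q\|_{X_0}^2 .
\end{equation}
Moreover $|\iint F\cdot\nabla(wq)|\lesssim\|F\|_{\mathcal Y}\|q\|_{X_0}$, $\|q\|_{X_0}^2\approx\sum\rho_j^2n_j^2$ and $\|F\|_{\mathcal Y}^2\approx\sum\rho_j^2f_j^2$.
\end{lemma}

\begin{proof}
We have $m_h^2/s\approx m^2/s+(hD)^{-1}$, and the right side decreases in $x$. Apply \eqref{Hardy} with $g=\nabla q$ and $t=h$. Then apply Hardy's inequality in $y$ and in $x$. This gives \eqref{Hardy2}. The rest follows from $|\nabla(wq)|\lesssim wQ_2$, from $\tm\lesssim m_h$, and from scaling.
\end{proof}

\subsection{$L^p_xL^q_y$ Embeddings}

We work in normalized variables, with $m=y/(1+y)$. Let $k$ be the frequency in $x$, so that $\nabla=(i\sqrt\nu k,\p_y)$. Set $\kk=1+|k|$ and $\tau:=\kk^{-1/3}+\nu^{1/4}$. For a function $p(y)$ with $p(0)=0$, define
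\[
N_k(p):=\kk\|(m+\tau)\nabla p\|+\kk^{\frac12}\|\sqrt m\nabla^2p\|+\tau^{-1}\|\nabla^2p\|+\|m\nabla^3p\| .
\]
For a function $p(x,y)$ on the half-plane, define $\|p\|_E^2:=\int N_k(\hat p(k))^2dk$.

\begin{lemma}\label{lem:emb}
Every term of $[p]_j$ other than $n_j$ is bounded by $C\|p\|_E$.
\end{lemma}

\begin{proof}
The $L^2$ terms are clear. Fix $k$, and write $p$ for $\hat p(k)$ and $N$ for $N_k(p)$. By the inequalities of Agmon and Hardy,
\begin{gather*}
\|Q_1\|_\infty\lesssim\|\nabla p\|^{\frac12}\|\nabla^2p\|^{\frac12},\qquad \|mQ_1\|_\infty\lesssim\|m\nabla^2p\|+\|\nabla p\|,\\
\|m^{-\frac14}Q_1\|^2\lesssim\|Q_1\|^2+\|Q_1\|\|Q_1\|_\infty,\qquad \|mp\|_\infty^2\le2\|mp\|\|mp_y\| .
\end{gather*}
Also $\|\nabla p\|\le\min(\kk^{-2/3},\nu^{-1/4}\kk^{-1})N$ and $\sqrt\nu|k|\,\|m\nabla^2p\|\le N$. Therefore
\[
\Big\|\frac m{\tm}Q_1\Big\|_\infty+\|m^{\frac34}\nabla^2p\|+\|m^{-\frac14}Q_1\|+\nu^{\frac14}\|mkp\|_\infty\lesssim\min\big(\kk^{-\frac12},\nu^{-1}\kk^{-\frac34}\big)N .
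\]
The $L^2_k$ norm of the minimum is $O(|\log\nu|^{1/2})$. This proves the four $L^\infty_x$ bounds.

For $y\le4$, Cauchy-Schwarz gives $|kp(y)|\lesssim\tau^{-1/2}N\le\min(\kk^{1/6},\nu^{-1/8})N$. We have just seen that $|kp(1)|\lesssim\nu^{-1/4}\kk^{-1/2}N$. Hence $|kp(1)|\lesssim\nu^{-1/16}N$. Moreover $|kp(y)-kp(1)|\lesssim m^{-1/2}N$. Treating $m\le\nu^{1/4}$ and $m\ge\nu^{1/4}$ separately, we obtain $m^{1/4}|kp|\lesssim\nu^{-1/16}N$ on $y\le4$.

To place the supremum in $y$ inside the $L^2_x$ norm, argue in the same way in physical space. By Plancherel, $\|p_x(\cdot,1)\|_{L^2_x}\lesssim\nu^{-1/16}\|p\|_E$. For each $x$ and $y\le 4$,
\[
|p_x(x,y)|\lesssim|p_x(x,1)|+\tm^{-\frac12}\|\tm\,p_{xy}(x,\cdot)\|_{L^2_y},\qquad m^{\frac14}\tm^{-\frac12}\le\nu^{-\frac1{16}} .\qedhere
\]
\end{proof}

\section{Global \textit{a-priori} Bounds}\label{sec:4}

\begin{theorem}\label{thm:lin}
For small $\eps$ and every $F\in\mathcal Y$, the equation $\mathcal Lq=\dv F$ has a unique solution $q\in X_0$. It satisfies $\|q\|_{\mathcal X}\lesssim\|F\|_{\mathcal Y}$.
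\end{theorem}

To obtain existence, we study the family
\begin{equation}\label{lam}
\mathcal Lq+\lambda D^{-2}(a^2q_y)_y=\dv F,\qquad q\in X_0,\quad F\in\mathcal Y,\quad \lambda\ge0 .
\end{equation}
On each strip $\{x<X\}$, the function $\psi=aq$ is in $H^2$, it vanishes on $\p\mathcal Q$ with its gradient, and $\Delta^2\psi\in\dv L^2$. By (C2), $\psi\in H^3$ there. Hence $q\in H^2$ and $m\nabla^3q\in L^2$ there. This regularity justifies the computations below.

\subsection{$X_0$ Estimates}

\begin{lemma}\label{lem:X0}
There are constants $K$ and $t>0$ such that, with $\Gamma:=\{x\ge t,\ tD\le y\le D/t\}$, solutions of \eqref{lam} satisfy
\begin{equation}\label{Garding}
c\|q\|_{X_0}^2+\lambda\iint\frac{wa^2q_y^2}{D^2}\le\iint F\cdot\nabla(wq)+C\iint_\Gamma\frac{wq_y^2}{D^2}.
\end{equation}
\end{lemma}

\begin{proof}
We apply the multiplier $-wq$. To be precise, we insert $\chi(x/X)$ and let $X\to\infty$. The extra terms are bounded by tails of the integrals in $\|q\|_{X_0}$ and \eqref{Hardy2}. Set $\mathcal K^2:=\iint w\omega^2Q_1^2\lesssim\|q\|_{X_0}^2$. A term is called an error if it is bounded by $C\mathcal K\|q\|_{X_0}+C(K^{-2/3}+\eps^{1/8})\|q\|_{X_0}^2$, with $C$ independent of $K$.

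\step{Step 1: Transport terms.} Since $(a^2)_x+(ab)_y=r$,
\begin{align*}
\iint T\cdot\nabla(wq)={}&\iint a^2|w'|\Big(\frac12q_y^2+\frac32\eps q_x^2\Big)-\eps\iint a^2w''qq_x\\
&-\iint r\Big(\frac w2|\nabla q|^2+\eps w'qq_x\Big)-\eps\iint abw'q_xq_y+\iint R\cdot\nabla(wq).
\end{align*}
The second line is an error, by \eqref{Rest}, $s\le d^2$ and $\sqrt\eps|b|\lesssim\eps^{3/8}m$.

The weight $w$ is a positive combination of powers $s^{-\mu}$ with $0<\mu\le1$. For each of them, use the sharp Hardy inequality
\[
\|s^{-\frac{\mu+3}2}aq\|\le\frac2{\mu+2}\|s^{-\frac{\mu+1}2}(aq_x+a_xq)\| .
\]
The term $a_xq$ yields an error, because $|a_xq|\lesssim Q_1/d$ and $\sqrt\eps D/(dh)\lesssim\eps^{1/8}$. Since $\frac{2(\mu+1)}{\mu+2}\le\frac43$, the $w''$ term is at most $\frac43\eps\iint a^2|w'|q_x^2$, up to errors. So the transport terms control $\frac16\iint a^2|w'||\nabla q|^2$.

\step{Step 2: Diffusive terms.} At the wall, $\Delta\psi=2a_yq_y$. Hence
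\begin{align*}
\iint\Delta^2\psi\,wq={}&\iint\nabla^2\psi:\nabla^2(wq)+2\int_{y=0}wa_yq_y^2\\
={}&\iint wa|\nabla^2q|^2+\int_{y=0}wa_yq_y^2-\iint wa_{yy}|\nabla q|^2+\iint wR':\nabla^2q\\
&+\iint\nabla^2\psi:\big(\nabla^2(wq)-w\nabla^2q\big).
\end{align*}
The wall term is nonnegative, and the next two terms are errors. The last integrand is at most $C\sqrt\eps s^{-1}wQ_2\,(m|\nabla^2q|+Q_1/D)$. We have $\sqrt m\lesssim hm_h/\sqrt s$ and $D^{-1}\lesssim m_h/h$. By \eqref{Hardy2}, the integral is at most $C\sup(\sqrt\eps h/s)\|q\|_{X_0}^2\lesssim K^{-2/3}\|q\|_{X_0}^2$. We now fix $K$ large.

\step{Step 3: The lower order term.} Let $\mathcal K_0^2:=\iint wq_y^2(y+D)^{-2}$. Integrate by parts in $x$, and use $|q|(y+D)^{-1}=m|q|/y$ together with Hardy's inequality in $y$. This gives
\[
\iint\frac{w\,\eps q_x^2}{(y+D)^2}\lesssim\iint\frac{w|q|}{(y+D)^2}\Big(|\nabla^2q|+\frac{\sqrt\eps}s|\nabla q|\Big)\lesssim\mathcal K_0\|q\|_{X_0}.
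\]
Thus $\mathcal K^2\lesssim\mathcal K_0\|q\|_{X_0}+\eps^{1/4}\|q\|_{X_0}^2$. By \eqref{Hardy2}, the regions $x\le t$ and $y\ge D/t$ contribute at most $Ct^{1/3}\|q\|_{X_0}^2$ to $\mathcal K_0^2$, once $x_0\le t$. For the region $y\le tD$ we use \eqref{Hardy}. Taking $t$ small proves \eqref{Garding}.
\end{proof}

Fix $\lambda_0$ so large that, for $\lambda=\lambda_0$, the last term of \eqref{Garding} is absorbed on the left. From now on $0\le\lambda\le\lambda_0$.

\subsection{$\frac12$ Level Estimates}

This subsection is in normalized variables. We begin with one Fourier mode and a shear flow.

\begin{lemma}\label{lem:OS}
Let $a_0(y)\approx m$, with $|a_0'|\lesssim(1+y)^{-1}$ and $|a_0''|+y|a_0'''|\lesssim(1+y)^{-2}$. There is $k_0$ such that the following holds for $|k|\ge k_0$ and $0<\nu\le1$. If $\psi=a_0p\in H^3\cap H^2_0(\mathbb R_+)$ solves $ik\dv(a_0^2\nabla p)-\Delta^2\psi=\dv F$, then
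\[
N_k(p)\lesssim\mathcal F:=\|F/(m+\tau)\| .
\]
\end{lemma}

\begin{proof}
Set $\mathcal A=|k|\|m\nabla p\|$, $\mathcal B=|k|^{1/2}\|\sqrt m\nabla^2p\|$ and $\mathcal S=\mathcal A+\mathcal B+\mathcal F$. For $0<\gamma\le1$ and $|k|\ge\gamma^{-3}$,
\begin{equation}\label{OS1}
|k|\tau\|\nabla p\|\le C\gamma\mathcal A+C_\gamma\mathcal B .
\end{equation}
If $|k|\le\nu^{-3/4}$, this is \eqref{Hardy} with $t=\gamma^{-1}|k|^{-1/3}$. Otherwise take $t=(\sqrt\nu|k|)^{-1}$, and use $\|\sqrt m\nabla p\|\le t\|\sqrt m\nabla^2p\|$.

Next we claim that
\begin{equation}\label{OS2}
\|\nabla^3\psi\|+\tau^{-1}\|\nabla^2p\|\lesssim\mathcal S .
\end{equation}
The bound on $\nabla^3\psi$ is (C2). On $y\ge\tau$, the norm of $\nabla^2p$ is at most $C(\tau|k|)^{-1/2}\mathcal B\lesssim\tau\mathcal B$. On $y\le\tau$, apply (C2) to $\chi(y/\tau)\psi$. A commutator $g$ that is not in divergence form is written as $-\p_y\int_y^\infty g$. We obtain
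\[
\|\nabla^3\psi\|_{L^2(0,\tau)}\lesssim\|F-ika_0^2\nabla p\|_{L^2(0,2\tau)}+\tau^{-1}\|\nabla^2\psi\|_{L^2(0,2\tau)}\lesssim\tau\mathcal S .
\]
Here we used $\|\nabla^2\psi\|_{L^2(0,2\tau)}\lesssim(\tau/|k|)^{1/2}\mathcal B+\|\nabla p\|\lesssim\tau^2\mathcal S$. Since $p=\frac y{a_0}\int_0^1\psi_y(ty)\,dt$, the norm of $\nabla^2p$ on $(0,\tau)$ is controlled by those of $\nabla^3\psi$ and $\nabla^2\psi$. This proves \eqref{OS2}.

Multiply the equation by $-\bar p$:
\[
ik\|a_0\nabla p\|^2+\int\Big(a_0|\nabla^2p|^2+2a_0'\nabla p\cdot\overline{\nabla p_y}+a_0''p\,\overline{p_{yy}}\Big)+2a_0'(0)|p_y(0)|^2=\int F\cdot\overline{\nabla p}.
\]
By \eqref{OS1}, the right side is $O(\mathcal F\mathcal S/|k|)$. The imaginary part gives
\[
\mathcal A^2\lesssim\mathcal F\mathcal S+|k|\|\nabla p\|\|\nabla^2p\|\lesssim(\mathcal F+\gamma\mathcal A+C_\gamma\mathcal B)\,\mathcal S .
\]
For $\gamma$ small, we get $\mathcal A\lesssim\mathcal B+\mathcal F$. In the real part, integrate the $a_0'$ term by parts. The wall term stays nonnegative, and
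\[
\mathcal B^2\lesssim\mathcal F\mathcal S+|k|\|\nabla p\|^2\lesssim\mathcal F\mathcal S+|k|^{-\frac13}\mathcal S^2 .
\]
So $\mathcal S\lesssim\mathcal F$ for large $k_0$. Finally, $\|m\nabla^3p\|\lesssim\|\nabla^3\psi\|+\|\nabla^2p\|+\|\nabla p\|$.
\end{proof}

\begin{proposition}\label{prop:local}
Solutions of \eqref{lam} satisfy $[q]_j\lesssim n:=\sum_{|i-j|\le1}(n_i+f_i)$.
\end{proposition}

\begin{proof}
Write the equation as $\dv\mathsf H=0$, where
\[
\mathsf H:=a^2\nabla q_x-\nabla\Delta\psi-G,\qquad G:=F-ab\nabla q_y-R-\lambda D^{-2}a^2q_y\,\jj .
\]
By \eqref{Rest} and \eqref{normal}, $\|G/\tm\|\lesssim n$. All commutators below are bounded pointwise by
\[
\mathcal C:=|G|+S^{-1}m^2Q_2+\sqrt\nu S^{-1}\big(m|\nabla^2q|+Q_1+Q_2\big)+\nu S^{-2}mQ_2 .
\]
Since $S\ge\nu^{3/4}$, we have $\|\mathcal C/\tm\|\lesssim n$.

\step{Step 1: Freezing coefficients, $j\ge1$.} Let $I$ be an interval of length $\theta S$ centered at $x_1\in I_j$, where $\theta$ is a small constant. Let $\zeta\in C_c^\infty(I)$ equal $1$ on the middle half of $I$. Set
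\[
a_0:=a(x_1,\cdot),\qquad \beta(x):=\frac{a_y(x,0)}{a_0'(0)},\qquad e:=\frac a\beta-a_0,\qquad p:=\zeta\beta q .
\]
Then $\zeta\psi=(a_0+e)p$. The factor $\beta$ ensures that $e=e_y=0$ at the wall. By \eqref{ab} and \eqref{normal}, on $I$,
\[
|\beta-1|+\frac{|e|}{m^2}+\frac{|e_y|}m+|e_{yy}|+y|e_{yyy}|\lesssim\theta .
\]
The same bounds hold for $i\ge1$ derivatives in $x$, with $S^{-i}$ in place of $\theta$.

Now $\dv(\zeta\mathsf H)=\sqrt\nu\zeta'\mathsf H_1$, and $\zeta'\mathsf H_1=\p_x\big(\sqrt\nu\zeta'(a^2q_x-\Delta\psi)\big)+O_\theta(\mathcal C/S)$. Also $\zeta\mathsf H=a^2\beta^{-1}\nabla p_x-\nabla\Delta(\zeta\psi)+O_\theta(\mathcal C)$. Therefore
\begin{equation}\label{frozen}
\dv(a_0^2\nabla p_x)-\Delta^2(a_0p)=\dv(F^1+F^2)+\sqrt\nu S^{-1}g,
\end{equation}
where $|g|\le C_\theta\mathcal C$ and
\[
|F^1|\le C\theta m\big(m|\nabla p_x|+m|\nabla^3p|+|\nabla^2p|\big)+C_\theta\mathcal C,\qquad F^2=e_{yy}(\nabla p+2p_y\jj)+e_{yyy}\,p\,\jj .
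\]
Multiplication by $e_{yy}$ or $ye_{yyy}$ has norm $O(\theta)$ on $L^2(I)$ and on $H^1_0(I)$. By interpolation,
\[
\|\hat F^2/(m+\tau)\|\le\|\kk^{\frac13}\hat F^2\|\lesssim\theta\|\kk^{\frac13}\nabla\hat p\|\le\theta\|p\|_E .
\]
For $|k|\ge1/|I|$, the last term of \eqref{frozen} is the divergence of $(\hat g/(ikS),0)$. Lemma \ref{lem:OS} applies to these frequencies if $\theta\le1/k_0$.

The other frequencies need no estimate. Indeed, a Hilbert-valued function supported in $I$ has at most a fraction $1/\pi$ of its squared $L^2$ norm in $|k|\le1/|I|$, and the weights $\kk$, $\kk\tau$, $\tau^{-1}$ increase with $|k|$. We conclude that
\[
\|p\|_E\le C\theta\|p\|_E+C_\theta n,
\]
and we fix $\theta$ to absorb the first term. Lemma \ref{lem:emb} now bounds $q=p/\beta$ on the middle half of $I$. When derivatives fall on $\beta$, the $L^2$ terms are bounded by $n$, and the other terms by using $|p|\le\int_I|p_x|\,dx$. Boundedly many such intervals cover $I_j$.

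\step{Step 2: The inlet, $j=0$.} Divide $x$ by $\eps^{3/4}$, divide $y$, $q$, $a$ by $\eps^{1/4}$, and multiply $G$ by $\eps^{1/4}$. Then $\dv\mathsf H=0$ holds with $\nu=1$ on $0<x<3K$. We have $a\approx\min(y,\eps^{-1/4})$, its derivatives of orders one to three are bounded, and
\[
\|\sqrt a\nabla^2q\|+\|(1+a)(|\nabla q|+|q|)\|+\|G/(1+a)\|\lesssim n .
\]
We shrink the interval slightly at each step. On unit squares along the wall, (C2) bounds $\psi$ in $H^3$. Hence $\|q\|_{H^2}\lesssim n$.

Test the equation with $\zeta^2q_x$, where the cut-off $\zeta(x)$ equals $1$ near $x=0$. This function vanishes on $\p\mathcal Q$. We have $\nabla\Delta\psi=a\nabla\Delta q+O(|\nabla^2q|+|\nabla q|+|q|)$, and $\nabla q=0$ on $x=0$. Integration by parts therefore gives
\[
-\iint\nabla\Delta\psi\cdot\nabla(\zeta^2q_x)=\frac12\int_{x=0}a\,q_{xx}^2+O(n^2).
\]
It follows that $\|\zeta a\nabla q_x\|\lesssim n$. Now apply (C2) on all unit squares, divide by $1+a$, and sum. We obtain
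\[
\|(1+a)\nabla q_x\|+\Big\|\frac a{1+a}\nabla^3q\Big\|+\|q\|_{H^2}\lesssim n .
\]
Cut off $q$ in $x$, and extend it to $x<0$ by a higher order reflection. The result $p$ obeys the same bounds, with $a$ frozen at $x=0$. An integration by parts gives
\[
\kk\|\sqrt a\nabla^2\hat p\|^2\lesssim\kk\|(1+a)\nabla\hat p\|\Big(\Big\|\frac a{1+a}\nabla^3\hat p\Big\|+\|\nabla^2\hat p\|\Big).
\]
In the original variables these bounds imply $\|p\|_E\lesssim n$, and Lemma \ref{lem:emb} applies.
\end{proof}

\subsection{Complete Linear Estimate}

\begin{lemma}\label{lem:low}
For small $\eps$, solutions of \eqref{lam} satisfy $\|q\|_{X_0}\lesssim\|F\|_{\mathcal Y}$, uniformly in $\lambda\in[0,\lambda_0]$.
\end{lemma}

\begin{proof}
Suppose not. Then there is a sequence of data and solutions, indexed by $N$, with $\eps\to0$, $\|q\|_{X_0}=1$ and $\|F\|_{\mathcal Y}\le1/N$. We may assume that $\lambda$ converges.

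\step{Step 1: Choice of scale.} Let $k_j$ be the normalized $L^2$ norm of $q_y$ on $\Gamma\cap I_j$. By \eqref{Garding}, $\sum\rho_j^2k_j^2\gtrsim1$. On the other hand, $\sum\rho_i^2(n_i^2+N^2f_i^2)\lesssim1$. So for some $j=j(N)$,
\begin{equation}\label{envelope}
\sum_i2^{-\sigma|i-j|}\rho_i^2(n_i^2+N^2f_i^2)\lesssim\rho_j^2k_j^2 .
\end{equation}
In particular $k_j>0$, and so $S_j\gtrsim1$. Use the normalized variables of $I_j$ on the whole quadrant, and divide $q$ and $F$ by $k_j$.

On each strip $I\times\mathbb R_+$ with $I\Subset(0,\infty)$, we now have $F\to0$ in $L^2$. By Proposition \ref{prop:local}, the functions $\nabla q$, $\nabla^2q$, $m\nabla q_x$ and $m\nabla^3q$ are bounded in $L^2$ there. Along a subsequence, $q_y$ converges strongly on compact sets, and its limit is not zero.

By Proposition \ref{prop:Pr}, $[a,b]$ converges, locally smoothly, to a solution of the Prandtl equation on $x>0$. It satisfies $a\approx y/(y+D)$ with $D^2=x+c$, $c\ge0$, and \eqref{ab} locally in $x$. We keep the same letters for the limits. For $i\le j$, we have $w|_{I_i}\gtrsim2^{2\sigma(j-i)}w|_{I_j}$. So \eqref{envelope} also gives
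\begin{equation}\label{zerodata}
\int_0^1\!\!\int_0^\infty a^2q_y^2\,dy\,\frac{dx}x<\infty .
\end{equation}

\step{Step 2: The limit vanishes.} In the limit, $T_2+\lambda D^{-2}a^2q_y-\psi_{yyy}$ is independent of $y$. It is square integrable in $y$, so it is zero. Since now $r=a_{yy}$, the function $U=q_y$ solves
\[
a^2U_x+abU_y+\lambda D^{-2}a^2U=aU_{yy}+3a_yU_y+a_{yy}U .
\]
In the von Mises variables of $a$, this says that $g:=D^{2\lambda}aU$ solves $g_x=(ag)_{\eta\eta}$. By the bounds above, $g_x$ and $(ag)_{\eta\eta}$ are in $L^2$ locally in $x$, and $ag=0$ at $\eta=0$.

By \eqref{zerodata}, $g(x_l)\to0$ in $L^2(d\eta)$ along some sequence $x_l\to0$. Hence $\mathcal G:=\int_0^xag\,dx'$ takes values in $H^2\cap H^1_0$, with $\mathcal G_{\eta\eta}=g$ and $\|\mathcal G_\eta(x_l)\|\to0$. Therefore
\[
\frac12\frac d{dx}\|\mathcal G_\eta\|^2=-\int\mathcal G_x\mathcal G_{\eta\eta}\,d\eta=-\int ag^2\,d\eta .
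\]
This forces $g=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lin}]
For $\lambda=\lambda_0$, the proof of Lemma \ref{lem:X0} shows that pairing with $-wq$ is coercive on $C_c^\infty(\mathcal Q)$. So (C3) solves \eqref{lam}. The map $q\mapsto D^{-2}a^2q_y\,\jj$ is bounded from $X_0$ to $\mathcal Y$. By Lemma \ref{lem:low} and the method of continuity, we reach $\lambda=0$. Summing Proposition \ref{prop:local} over $j$ gives the bound in $\mathcal X$.
\end{proof}

\section{Nonlinear Analysis}\label{sec:5}

\subsection{Nonlinear Change of Variables}

Near the wall, we add $aq$ to the stream function. Away from the wall, we use $q$ to displace the streamlines. Precisely, set
\begin{equation}\label{ansatz}
\varphi:=\chi(y/D)\,aq,\qquad \xi:=(1-\chi(y/D))\,q,\qquad \Psi(x,y-\xi):=\hat\Psi(x,y):=\Psi^a+\varphi .
\end{equation}
If $|\xi_y|\le\frac12$, then $(x,y)\mapsto(x,y-\xi)$ is a diffeomorphism of $\mathcal Q$, with Jacobian $J=1-\xi_y$. It transforms $\nabla$ into $A\nabla$, where $A:=\mathrm{Id}+J^{-1}\nabla\xi\otimes\jj$. By the Piola identity, $J$ times the left side of \eqref{stream} becomes $\dv\mathcal H(q)$, where
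\begin{equation}\label{calH}
\mathcal H(q):=A^T\big((a+\varphi_y)\p_x+(b-\varphi_x)\p_y\big)(A\nabla\hat\Psi)-JA^TA\nabla\Big(J^{-1}\dv\big(JA^TA\nabla\hat\Psi\big)\Big).
\end{equation}
We have $\mathcal H(0)=H^a$. To first order in $q$, $\Psi-\Psi^a=\varphi+a\xi=aq$. Hence $\dv\mathcal H'(0)q=\mathcal Lq-\p_y(\xi\mathcal E^a)$. With $\mathcal N(q):=\mathcal H(q)-\mathcal H(0)-\mathcal H'(0)q$, equation \eqref{stream} becomes
\begin{equation}\label{fixed}
\mathcal Lq=\dv\big(-F^a+\xi\mathcal E^a\jj-\mathcal N(q)\big).
\end{equation}

\begin{lemma}\label{lem:NL}
If $\nu^{-\sigma}([q]_j+[q']_j)$ is small, then in normalized variables on $I_j$,
\[
\|(\mathcal N(q)-\mathcal N(q'))/\tm\|\lesssim\nu^{-\frac1{16}-\sigma}\big([q]_j+[q']_j\big)[q-q']_j .
\]
\end{lemma}

\begin{proof}
\textit{Step 1: $y\le1$.} Here $\mathcal N(q)=B(\psi,\psi)$ with $\psi=aq$, and
\[
\|B(\psi,\psi')/\tm\|\le\|\psi_y/\tm\|_\infty\|\nabla\psi'_x\|+\|m^{-\frac34}\psi_x\|_{L^2_xL^\infty_y}\|m^{-\frac14}\nabla\psi'_y\|_{L^\infty_xL^2_y}.
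\]
By \eqref{ab} and \eqref{ab2},
\begin{align*}
|\psi_y|&\lesssim mQ_1, & |\nabla\psi_x|&\lesssim m|\nabla q_x|+|q_x|+Q_1/d,\\
|\nabla\psi_y|&\lesssim m|\nabla^2q|+Q_1, & |\psi_x|&\lesssim m|q_x|+m|q|/d^2 .
\end{align*}
Since $\|Q_1\|\lesssim d^2n_j$, each product has one factor costing $\nu^{-\sigma}$ and one costing $\nu^{-1/16}$.

\step{Step 2: $y\ge1$.} Let $z=(\nabla\xi,\nabla\varphi)$. The point of \eqref{calH} is that $\xi_x$ occurs only through $z$. The field $\nabla\Psi^a$ and its first two $\nabla$-derivatives are bounded, and $|b|+|\p_x\nabla\Psi^a|\lesssim1/d$. So $\mathcal H(q)$ is a finite sum of terms $\Pi(x,y,z)Z$. Here $\Pi$ and its $z$-derivatives are bounded for $|z|\le\frac12$, and $Z$ is a component of one of
\[
d^{-1},\qquad d^{-1}\nabla z,\qquad z_x,\qquad \nabla^2z,\qquad \varphi_x,\qquad \varphi_xz_y,\qquad \nabla z\otimes\nabla z .
\]
Note that $\varphi$ is supported in $y\le4$. By the definition of $[q]_j$,
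\begin{gather*}
\|z\|_\infty+\|z_y\|_{L^\infty_xL^2_y}\lesssim\nu^{-\sigma}[q]_j,\qquad \|z_x\|+\|\varphi_x\|_{L^2_xL^\infty_y}\lesssim\nu^{-\frac1{16}}[q]_j,\\
\|\nabla^2z\|+S^{-\frac12}(\|z\|+\|\nabla z\|)\lesssim[q]_j .
\end{gather*}
Apply the Gagliardo-Nirenberg inequality in the variables $(x/\sqrt\nu,y)$, on squares of side comparable to $\min(1,S/\sqrt\nu)$. It gives
\[
\|\nabla z\|_{L^4}^2\lesssim\|z\|_\infty\big(\|\nabla^2z\|+(1+\sqrt\nu/S)\|\nabla z\|\big)\lesssim\nu^{-\sigma}[q]_j^2 .
\]
Since $z$ and $\varphi$ are linear in $q$, and $d^{-1}\lesssim S^{-1/2}$, Taylor's formula in $z$ proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\textit{Step 1: Contraction.} On the ball $\|q\|_{\mathcal X}\le\eps^{1/5}$ we have $[q]_j\le\eps^{1/5}\rho_j^{-1}\lesssim\nu^{3/40}$. By Lemma \ref{lem:NL}, $\mathcal N:\mathcal X\to\mathcal Y$ has Lipschitz constant $O(\eps^{1/80-\sigma})$ on this ball. By \eqref{Hardy2}, \eqref{resid} and \eqref{scales},
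\[
\|\xi\mathcal E^a\jj\|_{\mathcal Y}\lesssim\sup_{y\ge D}\big(h^2y|\mathcal E^a|\big)\,\|q\|_{X_0}\lesssim\eps^{\frac18}\|q\|_{\mathcal X}.
\]
By Theorem \ref{thm:lin} and \eqref{Fa}, equation \eqref{fixed} has a unique solution in the ball, and
\begin{equation}\label{qsize}
\|q\|_{\mathcal X}\lesssim\eps^{\frac14-\sigma},\qquad [q]_j\lesssim\kappa\nu^{-\sigma}.
\end{equation}
The function $\Psi$ of \eqref{ansatz} is an $H^3_{loc}$ solution of \eqref{stream}. It is smooth in $\mathcal Q$, and $C^2$ up to the boundary by (C2). It has the same Cauchy data on $\p\mathcal Q$ as $\Psi^a$. Also $z\to0$ as $y\to\infty$, because $z\in H^2$ on each strip, away from the wall. Thus \eqref{BC} holds.

\step{Step 2: Pointwise bounds.} Use normalized variables, and set $\mu:=\kappa\nu^{-2\sigma}$. By \eqref{normal}, $\mu\lesssim\kappa^{1-\delta}$. For $y\ge1$ we have $|z|+|\xi|/y\lesssim\mu$, and $|y\p_y\nabla\Psi^a|\lesssim1$. For $y\le1$ we have $|\nabla\psi|\lesssim mQ_1\lesssim\mu\tm$. So $|\nabla(\Psi-\Psi^a)|\lesssim\mu\tm$ everywhere.

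We must replace $\tm$ by $m$ for $y\le\nu^{1/4}$. Divide $x$ by $\nu^{3/4}$, $y$ by $\nu^{1/4}$, and the stream functions by $\nu^{1/2}$. On unit squares along the wall, $|\nabla\psi|\lesssim\mu$, $\Psi^a$ is bounded in $C^2$, and
\[
\Delta^2\psi=\dv\big(\nu^{\frac14}H^a+B(\Psi,\psi)+B(\psi,\Psi^a)\big).
\]
Here $|H^a|\lesssim1$ by the proof of Lemma \ref{lem:app}, and $\nu^{1/4}\lesssim\mu$. This is a linear equation for $\psi$ with bounded coefficients. So (C2), with $p>2$, gives $\|\psi\|_{C^2}\lesssim\mu$. Since $\nabla\psi=0$ at the wall, we conclude that $|\nabla(\Psi-\Psi^a)|\lesssim\mu m$ on $\mathcal Q$. As $|a-\bu|+\sqrt\nu|b|\lesssim\kappa m$, the first estimate in \eqref{main} follows.

Finally, $\Psi_x(x,y-\xi)=-b+\varphi_x+J^{-1}\hat\Psi_y\xi_x$. Hence $|v^\eps|\lesssim\sqrt\nu(d^{-1}+\|mq_x\|_\infty)\lesssim\nu^{1/4}\mu$, which is the second estimate. \qed

\section{Optimality and Downstream Asymptotics}\label{sec:6}

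\subsection{Proof of Theorem \ref{thm:sharp}(1)}

Near the inlet, the Prandtl streamlines move faster than the Navier-Stokes streamlines can. Let $x_1=\eps^{3/8+6\sigma}$ and $y_1=\eps^{1/8-6\sigma}$.

With $W_0=W|_{x=0}$, we have $(\p_x-\su\p_\eta^2)(W-W_0)=2\su\,U_0''/U_0$, where $U_0$ and $U_0''$ are evaluated on the streamline $\eta$. For small $x$ and $\eta$, the right side has the sign $\pm$ of $U_0''(0)$, and size $\approx1$. The function $\zeta=x\eta/(\eta+x^{2/3})$ satisfies $|\zeta_x|+\su|\zeta_{\eta\eta}|\lesssim1$. On a line $\eta=\eta_0$, with $\eta_0$ small, we have $\pm(W-W_0)\gtrsim x$ for small $x$. By comparison, $\pm(W-W_0)\gtrsim\zeta$.

The height $\int_0^\eta W^{-1/2}$ of a streamline with $x^{2/3}\le\eta\le\eta_0$ therefore changes by at least $c\int_0^{x^{2/3}}\zeta\eta^{-3/2}d\eta\approx x^{2/3}$. Thus
\[
|\bar\Psi-\Psi_0|(x_1,y_1)\gtrsim y_1x_1^{\frac23}=y_1\eps^{\frac14+4\sigma}.
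\]
On the other hand, $\Psi=\Psi_0+U_0q$ for $x\le x_*$ and $y\le1$. By \eqref{qsize}, $n:=\|m\nabla q_x\|_{L^2(x\le x_*)}\lesssim\eps^{1/8-\sigma}$. Integrating from $x=0$ gives $\|mq_y(x_1)\|\le x_1^{1/2}n$ and $\sqrt\eps\|mq(x_1)\|\le x_1^{3/2}n$. We estimate $q(x_1,1)$ by Agmon's inequality, and then integrate down to $y_1$:
\[
|q(x_1,y_1)|\lesssim\big(\eps^{-\frac14}x_1+y_1^{-\frac12}x_1^{\frac12}\big)n\lesssim\eps^{\frac14+5\sigma}.
\]
Hence $|\Psi-\bar\Psi|(x_1,y_1)\gtrsim y_1\eps^{1/4+4\sigma}$. So $|u^\eps-\bu|\gtrsim\eps^{1/4+4\sigma}$ at some point $(x_1,y)$ with $y\le y_1$. There $\bu\lesssim y_1$. Since $10\sigma\le\delta$, both claims follow. \qed

\subsection{Proof of Theorem \ref{thm:sharp}(2)}

Here $\eps$ is fixed, and constants may depend on it. Suppose that $|u^\eps-\bu|\lesssim\xx^{-1/4-\delta}$. Let $\alpha=\frac12+\delta$ and $\mathcal Z=\{2y\ge(x+R_0)^\alpha\}$, with $R_0$ so large that $y\ge4D$ on $\mathcal Z$. Set $G=\Psi^a-\Psi_0$, $\psi=aq$ and $\Theta=G+\psi$. Then $\Theta=\nabla\Theta=0$ on $x=0$.

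\step{Step 1: The outer equation.} Recall that $f(t)-t+\beta$ and its derivatives decay exponentially, for some $\beta>0$. So on $\mathcal Z$, up to terms that decay faster than any power of $y$, the function $G$ equals $-\beta(D-1)$ times the cut-offs in \eqref{Psia}. In the same sense, $|\nabla^kG|\lesssim D^{1-2k}\mathbf 1_{y\lesssim x}$.

By \eqref{ansatz}, $\Psi_y(x,y-q)=a/(1-q_y)$ on $\mathcal Z$. Our assumption and \eqref{qsize} then give
\begin{equation}\label{contra}
|\Theta_y|\lesssim\xx^{-\frac14-\delta},\qquad |\Theta_x|\lesssim1,\qquad |\psi|\lesssim y\xx^{-\frac15}\qquad\text{on }\mathcal Z .
\end{equation}
On $\mathcal Z\cap\{x\approx S\}$ with $S\ge1$, estimates \eqref{qsize}, \eqref{resid} and Lemma \ref{lem:NL} give
\[
\|\nabla\psi\|\lesssim S^{\frac12+\sigma},\quad \|\nabla^2\psi\|\lesssim S^\sigma,\quad \|\nabla\psi_x\|\lesssim S^{-\frac7{16}+\sigma},\quad \|\mathcal N(q)\|+\|\xi\mathcal E^a\|\lesssim S^{-\frac{11}{16}+3\sigma}.
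\]
So $H^a-\nabla G_x$, $T-\nabla\psi_x-b\nabla\psi_y$, $b_y\nabla\psi$, $\mathcal N(q)$ and $\xi\mathcal E^a$ all belong to $L^1_xL^2_y(\mathcal Z)$. Hence \eqref{fixed} takes the form
\begin{equation}\label{outer}
\Delta\Theta_x=\dv F_0+\nabla^2:G_0\quad\text{on }\mathcal Z,\qquad F_0\in L^1_xL^2_y,\qquad \|G_0\|_{L^2(x\le S)}\lesssim S^\sigma,
\end{equation}
where $G_0=(1-\chi(x))(\Delta\psi\,\mathrm{Id}-b\,\jj\otimes\nabla\psi)$.

\step{Step 2: A test function.} For $R\gg R_0$, set
\[
\Phi:=-\operatorname{Im}\Big(1+\frac{x+i\sqrt\eps y}R\Big)^{-5},\qquad \Phi_1:=\int_0^x\Phi,\qquad \zeta:=\chi\Big(\frac{(x+R)^\alpha}y\Big).
\]
Then $\Delta\Phi=0$, $\Phi(x,0)=0$ and $\Phi_y(x,0)=5\sqrt\eps R^{-1}(1+x/R)^{-6}$. Also $|\nabla^k(\zeta\Phi_1)|\lesssim y^{1-k}(1+y/R)^{-5}$ for $k\le2$. Testing \eqref{outer} with $\zeta\Phi_1$ gives
\begin{equation}\label{tested}
\iint\nabla\Theta\cdot\nabla(\zeta\Phi)=-\iint F_0\cdot\nabla(\zeta\Phi_1)+\iint G_0:\nabla^2(\zeta\Phi_1)-\iint\nabla\Theta\cdot\nabla(\zeta_x\Phi_1).
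\end{equation}
The first term on the right is at most $CR^{1/2}\|F_0\|_{L^1_xL^2_y(2y\ge R^\alpha)}=o(R^{1/2})$.

For the other two terms, decompose dyadically according to $x+R\approx S$. On each piece, $\zeta$ is supported in $y\gtrsim S^\alpha$, and $\zeta_x$ in $y\approx S^\alpha$. There $|\p_y(\zeta_x\Phi_1)|\lesssim S^{-1}(1+S^\alpha/R)^{-5}$, and the bound for $\p_x(\zeta_x\Phi_1)$ has an extra factor $S^{\alpha-1}$. By \eqref{contra} and \eqref{outer}, both terms are at most
\[
C\sum_{S\ge R}S^{\frac14}(1+S^\alpha/R)^{-5}\lesssim R^{\frac1{4\alpha}}=o(R^{\frac12}).
\]

The left side of \eqref{tested} equals $-\iint\Theta\,\Delta(\zeta\Phi)$. The function $\Delta(\zeta\Phi)$ is supported in $y\approx(x+R)^\alpha$, and is $O((Ry)^{-1}(1+x/R)^{-6})$. By \eqref{contra}, $\psi$ contributes $O(R^{\alpha-1/5})=o(R^{1/2})$. The range $x\lesssim R^\alpha$ also contributes $o(R^{1/2})$. Elsewhere on the support, $G=-\beta(D-1)+o(1)$. Finally,
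\[
\int_0^\infty\Delta(\zeta\Phi)\,dy=-\int_0^\infty\Delta((1-\zeta)\Phi)\,dy=(1+o(1))\,\Phi_y(x,0).
\]
So the left side is $\beta\int_0^\infty(D-1)\Phi_y(x,0)\,dx+o(R^{1/2})\gtrsim R^{1/2}$. This is a contradiction. \qed

\subsection{Proof of Corollary \ref{cor}}

By Theorem \ref{thm:main}, we may replace $u^\eps$ by $\bu$ in the two convergence statements. We compare $\bu$ with a second Prandtl solution $\bu'$. In (1) it is the Blasius solution with outer velocity $U_\infty$, and in (2) it is $u_P$. Fix a large number $N$.

For $y\ge ND$, \eqref{gest} shows that each solution is within $O(1/N)$ of its datum. So the error in this region is at most $C/N+C\sup_{y\ge N}|U_0-U_\infty|$ in (1), and $C/N+C\sup_{y\ge N}|U_P-1|$ in (2).

For $y\le ND$, rescale $(x,\eta)$ by the current values of $(D^2,D)$. Kato's inequality gives
\[
\frac d{dx}\int|\su-\su'|e^{-\eta}d\eta\lesssim\int|\su-\su'|e^{-\eta}d\eta .
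\]
In both limits, the initial value of this integral tends to zero. The rescaled solutions are equicontinuous in $\eta$, and comparable to $\min(\sqrt\eta,1)$. So $\su-\su'\to0$ and $\int_0^\eta(1/\su-1/\su')\to0$ locally uniformly. Hence $\bu-\bu'\to0$ uniformly on $y\le ND$. In (2), also $u_E(Y)\to1$ there. Letting $N\to\infty$ proves both convergence statements.

Finally, suppose $u_E(Y_0)\ne1$. At $Y=Y_0$ we have $|u^\eps|+|u_P|\lesssim m\le Y_0/\sqrt{\eps x}$. So $|u^\eps-u_{cl}|\ge\frac12|u_E(Y_0)-1|$ once $\eps x$ is large. \qed

\end{document}
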